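# Sharp return probabilities for long-range percolation, and a continuously varying logarithmic exponent in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact order of the return probability of simple random walk on long-range percolation on $\mathbb Z^d$, with all nearest-neighbour edges present, for every $(d,s)\ne(1,2)$. For $d=2$, $s=4$ it is $n^{-1}(\log n)^{-\pi^2\beta/(\pi^2\beta+2)}$, where $\beta$ is the intensity of long edges. In all other cases we obtain an asymptotic equivalent. The results hold almost surely and in mean.

## 1. Results

Fix $d\ge1$, $\beta>0$ and $s=d+\alpha$ with $\alpha>0$. Each edge $\{x,x+z\}$ of the complete graph on $\mathbb Z^d$ is independently open with probability $q_z$, where
$$q_z=1\quad(|z|=1),\qquad q_z=1-\exp(-\beta|z|^{-s})\quad(|z|>1),$$
and $|\cdot|$ is the Euclidean norm. Can, Croydon and Kumagai [1] take $\beta=1$.

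Let $\mu(x)$ be the degree of $x$ and $\bar\mu=\mathbb E\mu(0)$. Let $X$ be simple random walk on the open graph, and put $p_n(x,y)=P_x(X_n=y)/\mu(y)$. Apart from $(d,s)=(1,2)$ there are three regimes, each with a length scale $a(t)$ and a time scale $\phi(r)$.

| Regime | Condition | $a(t)$ | $\phi(r)$ |
|---|---|---|---|
| stable | $\alpha<2\wedge d$ | $t^{1/\alpha}$ | $r^\alpha$ |
| critical | $\alpha=2\le d$ | $t^{1/2}(\log t)^{\gamma/2}$ | $r^2(\log r)^{-\gamma}$ |
| diffusive | $\alpha>2\wedge d$ | $t^{1/2}$ | $r^2$ |

Here
$$\gamma=1\quad(d\ge3),\qquad \gamma=\frac{\pi^2\beta}{\pi^2\beta+2}\quad(d=2).$$

### Previous results

The main theorem of [1] determines $p_{2n}(0,0)$ up to powers of $\log n$. The best results I know are as follows; see also the account in [11, §2.2].

* **Stable regime.** The upper bound is $n^{-d/\alpha}(\log n)^{C}$, due to Crawford and Sly [2]. The lower bound $cn^{-d/\alpha}$ follows from [1] and the scaling limits of Crawford–Sly [3] and Berger–Tokushige [4].
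* **Critical regime.** By [1], $n^{d/2}\,\mathbb Ep_{2n}(0,0)$ lies between $c(\log n)^{-d/2-\varepsilon}$ and $C$. The almost sure bounds are $c(\log n)^{-5d/2-4-\varepsilon}$ and $C(\log n)^{(d-1)/2}$. Berger [12] proved recurrence for $d=2$. For a different model, with conductances uniformly comparable to $|z|^{-d-2}$, Bou-Rabee and Dario [9] obtain the scale $\sqrt{t\log t}$ in every dimension.
* **Diffusive regime.** The annealed order is found in [1]. For quenched bounds without logarithms and local limit theorems under moment conditions, see [6, 7, 8].
* **The point $(1,2)$.** This case is treated in [10, 11]. There the heat kernel oscillates.

### New results

**Theorem 1.** Let $d=2$ and $s=4$. There are deterministic $c,C\in(0,\infty)$ such that almost surely, for all large $n$,
$$\frac{c}{n(\log n)^{\gamma}}\le p_{2n}(0,0)\le\frac{C}{n(\log n)^{\gamma}},\qquad \gamma=\frac{\pi^2\beta}{\pi^2\beta+2}.$$
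The same bounds hold for $\mathbb Ep_{2n}(0,0)$ for all $n\ge2$.

**Theorem 2.** Let $(d,s)\notin\{(1,2),(2,4)\}$. Then, almost surely and in every $L^p$ with $p<\infty$,
$$a(n)^d\,p_n(0,0)\longrightarrow\kappa:=\frac1{\bar\mu(2\pi)^d}\int_{\mathbb R^d}\mathrm e^{-\Psi(k)}\,dk\in(0,\infty).$$
In the stable, critical and diffusive regimes respectively, $\Psi(k)$ equals
$$\frac{\vartheta\beta}{\bar\mu}\int_{\mathbb R^d}\frac{1-\cos k\cdot z}{|z|^{s}}\,dz,\qquad \frac{\vartheta\beta|\mathbb S^{d-1}|}{4d\bar\mu}|k|^2,\qquad \frac{\sigma^2}{2}|k|^2 .$$
Here $\vartheta=\mathbb E[(1+R+R')^{-1}]$, where $R,R'$ are independent copies of the effective resistance from $0$ to infinity, and $\sigma^2$ is the usual diffusivity.

These theorems answer Open Question 1 of [1], which asks for the optimal logarithmic exponents. The new cases are the stable and critical regimes. I claim no priority in the diffusive regime, which the same proof covers. I do not prove that a limiting constant exists in Theorem 1.

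We use textbook facts on electrical networks [18] and standard probabilistic inequalities. In the diffusive regime only, we also use two known results.

* **(D1)** If $s>2d$, then $X$ satisfies a quenched invariance principle with covariance $\sigma^2I$, $\sigma>0$ ([3, 5]; see [1, Theorem 1.1(b)]).
* **(D2)** If $s>d+2$, then $X_n/\sqrt n$ converges in law to $N(0,\sigma^2I)$, $\sigma>0$, under the annealed law weighted by $\mu(0)/\bar\mu$ [13, 14].

### Where $\gamma$ comes from

This paragraph is heuristic. In the plane, let $D(n)$ be the conductivity and $R(n)$ the two-point resistance at length $\mathrm e^n$. A long edge is in series with the resistance needed to reach its endpoints, so $D'\approx\pi\beta/(2R)$. Also $R'\approx1/(\pi D)$. This system gives $D\asymp n^\gamma$.

Section 3 constructs a strict subsolution and supersolution of the system. Sections 4 and 6 transfer them to the random graph, using orthogonal random flows and orthogonal corrections of test functions. The passage to heat kernels adapts Nash's arguments [15], the multiscale Poincaré inequality [16], and variance estimates in the style of Gloria and Otto [17].

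## 2. Notation

An event holds *with overwhelming probability in $t$* (w.o.p.) if its complement has probability $O(t^{-\infty})$, meaning $O(t^{-p})$ for every $p$. A *dyadic* number is a power of two. We write $f_Q$ for the unweighted mean of $f$ on $Q$.

Orient each edge as $e=(e^-,e^+)$. Let $\xi_e$ indicate that it is open, and put $q_e=\mathbb E\xi_e$ and $\nabla_ef=f(e^+)-f(e^-)$. Its *scale* is $n(e)=\lceil\log|e|\rceil$, so nearest-neighbour edges have scale $0$. Put $L_n=\mathrm e^n$ and
$$\mathcal E(f)=\sum_e\xi_e|\nabla_ef|^2 .$$
The form $\mathcal E_A$ uses only edges inside $A$. The forms $\mathcal E_{<n},\mathcal E_{\le n},\mathcal E_{>n}$ use only the indicated scales.

A finitely supported function $\theta$ on edges is a *flow from $\nu$ to $\nu'$* if $\sum_e\theta(e)\nabla_ef=\nu'(f)-\nu(f)$ for all $f$. Its energy is $\|\theta\|^2=\sum_e\theta(e)^2$. If it uses only open edges inside $A$, then
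$$|\nu'(f)-\nu(f)|^2\le\|\theta\|^2\,\mathcal E_A(f).\tag{2.1}$$
Recall that the nearest-neighbour resistance between two points of a cube of side $r\ge2$ is at most $C$ if $d\ge3$, and at most $C\log r$ if $d=2$.

Let $Y$ be $X$ run by a rate-one Poisson clock. Put $h_t(x,y)=P_x(Y_t=y)/\mu(y)$ and $h_t=h_t(0,\cdot)$. Write $\|\cdot\|_\mu$ for the $L^2(\mu)$ norm and $\|\cdot\|_2$ for the unweighted norm. By the spectral theorem, $h_t(0)$ is nonincreasing and
$$\|h_t\|_\mu^2=h_{2t}(0),\qquad\mathcal E(h_t)\le h_t(0)/t,\qquad\|\partial_th_t\|_\mu^2\le h_t(0)/t^2.\tag{2.2}$$
Likewise $p_{2n}(0,0)$ is nonincreasing and dominates $p_{2n+1}(0,0)$. Poisson concentration therefore gives
$$c\,p_{2n}(0,0)\le h_n(0),\qquad h_{4n}(0)\le p_{2n}(0,0)+\mathrm e^{-cn}.\tag{2.3}$$

## 3. Two deterministic planar networks

In this section $d=\alpha=2$. Put $\delta=\frac14\min(\gamma,1-\gamma)$, $w_\pm(0)=1$, and
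$$w_\pm(v)=v^{\gamma-1}\big(1\pm\tfrac12v^{-\delta}\big)\qquad(v\ge1).$$
Define conductances $c_e^\pm=q_ew_\pm(n(e))$ and forms $\mathcal D_\pm(f)=\sum_ec_e^\pm|\nabla_ef|^2$. For either sign let
$$D(v)=1+\frac{\pi\beta}2\int_1^{v\vee1}w,\qquad Z(n)=\int_0^n\frac{dv}{D(v)} .$$
Since $\sum_{n(z)=m}q_z|z|^2=2\pi\beta+O(1/L_m)$,
$$\tfrac14\sum_{|z|\le\mathrm e^v}c_z|z|^2=D(v)+O(1).\tag{3.1}$$
Integration gives
$$D_\pm(v)=\frac{\pi\beta}{2\gamma}v^\gamma\Big(1\pm\frac{\gamma\,v^{-\delta}}{2(\gamma-\delta)}+O(v^{-\gamma})\Big),$$
$$Z_\pm(n)=\frac{2\gamma\,n^{1-\gamma}}{\pi\beta(1-\gamma)}\Big(1\mp\frac\Lambda2n^{-\delta}+O(n^{-2\delta})\Big),\qquad\Lambda=\frac{\gamma(1-\gamma)}{(\gamma-\delta)(1-\gamma-\delta)}>1 .$$
The definition of $\gamma$ says exactly that $2\gamma/(\pi\beta(1-\gamma))=\pi$. Hence, with $c_0=(\Lambda-1)/2>0$,
$$w_\pm(n)Z_\pm(n)/\pi=1\mp c_0n^{-\delta}+O(n^{-2\delta}).\tag{3.2}$$
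We also have $\int_0^nD^{-2}=O(n^{-2\delta}Z(n))$.

**Lemma 3.** Let $e$ have sufficiently large scale $n$. There is a unit flow $\theta$ from $e^-$ to $e^+$, using edges of scale $<n$ inside $e^-+[-L_n^3,L_n^3]^2$, such that
$$\sum_{e'}\theta(e')^2/c^+_{e'}\le 1/w_+(n)-1 .$$

*Proof.* Let $\mathcal D'$ be $\mathcal D_+$ restricted to scales $<n$. Its Fourier symbol is
$$S(k)=\sum_{n(z)<n}c_z^+(1-\cos k\cdot z)\ge c|k|^2,\qquad k\in[-\pi,\pi]^2.$$
Let $|k|=\mathrm e^{-v}$ with $0\le v\le n-1$. Expanding the cosine for $|z|\le\mathrm e^v$ and using (3.1) gives $S(k)=|k|^2(D(v)+O(1))$.

Put $z=e^+-e^-$. For finitely supported $f$, Cauchy–Schwarz gives $|\nabla_ef|^2\le R_e\mathcal D'(f)$, where
$$R_e=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{2(1-\cos k\cdot z)}{S(k)}\,dk=\frac{Z_+(n)}\pi\big(1+O(n^{-2\delta})\big).$$
To evaluate the integral, note that the regions $|k|>1$ and $|k|<1/L_{n-1}$ contribute $O(1)$. In between, the angular mean of $\cos k\cdot z$ is $O((|k||z|)^{-1/2})$.

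We now localise. Write $B_r=e^-+[-r,r]^2$, and let $f$ have $\mathcal D'$-energy $1$ inside $B_{L_n^3}$. There are at least $cn$ disjoint annuli $A=B_{4r}\setminus B_r$ with $L_n\le r\le L_n^3/4$. On one of them the nearest-neighbour energy is at most $C/n$. The lattice Poincaré inequality gives $\sum_A|f-f_A|^2\le Cr^2/n$ there.

Take a $1/r$-Lipschitz function $\chi$ with values in $[0,1]$, equal to $1$ on $B_{2r}$ and to $0$ off $B_{3r}$. Edges of scale $<n$ on which $\chi$ varies lie in $A$. By the product rule and (3.1),
$$\mathcal D'\big(\chi(f-f_A)\big)^{1/2}\le1+C(D(n)/n)^{1/2}=1+O(n^{-2\delta}).$$
The function $\chi(f-f_A)$ has the same increment on $e$ as $f$. So the resistance inside the box is at most $R_e(1+O(n^{-2\delta}))$. By (3.2) this is at most $(1-\frac12c_0n^{-\delta})/w_+(n)\le 1/w_+(n)-1$. Thomson's principle finishes the proof. ∎

With the minus sign, define
$$f_N(x)=\frac1{Z(N)}\int_{\log(|x|\vee1)}^N\frac{dv}{D(v)}\quad(|x|\le L_N),\qquad f_N(x)=0\quad(|x|>L_N).$$
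Then $f_N(0)=1$, and
$$0\le f_N(x)-f_N(y)\le\frac{\log(|y|/|x|)}{Z(N)D(\log|x|)}\qquad(1\le|x|\le|y|).\tag{3.3}$$

**Lemma 4.** $\mathcal D_-(f_N)\le\dfrac{2\pi}{Z_-(N)}\big(1+O(N^{-2\delta})\big)$.

*Proof.* Charge each edge $\{x,x+z\}$ to an endpoint $x$ of smaller norm. The origin is charged $O(Z(N)^{-2})$. For $x\ne0$ and $|z|\le|x|$ use
$$\log\frac{|x+z|}{|x|}\le\frac{(x\cdot z)_+}{|x|^2}+\frac{|z|^2}{2|x|^2}.$$
For $|z|>|x|$ use the bound $\log(1+|z|/|x|)$. By lattice symmetry, (3.1) and (3.3), the charge at $x$ is at most
$$\frac{D(\log|x|)+O(1)}{Z(N)^2D(\log|x|)^2|x|^2}.$$
The sum over $1\le|x|\le L_N$ is $Z(N)^{-2}\big(2\pi Z(N)+O(\int_0^ND^{-2})\big)$. ∎

## 4. Flows between adjacent cubes

**Proposition 5.** Let $Q$ be a cube of dyadic side $r$, and $Q'=Q+r\mathbf u$ with $\mathbf u$ a coordinate unit vector. Let $Q^*$ be the cube of side $5r$ concentric with $Q$. In each of the three regimes, w.o.p. in $r$,
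$$|f_Q-f_{Q'}|^2\le C\phi(r)r^{-d}\,\mathcal E_{Q^*}(f)\quad\text{for all }f.\tag{4.1}$$

By (2.1), it suffices to find an open flow in $Q^*$ between the uniform measures on $Q$ and $Q'$, with energy at most $C\phi(r)r^{-d}$. Straight lattice paths always give energy at most $Cr^{2-d}$. This settles the diffusive regime.

### 4.1 The critical regime

Put $c_e=c_e^+$ if $d=2$, and $c_e=q_e$ if $d\ge3$.

For $e$ of scale $n\ge1$, let $\rho_e$ be the unit current from $e^-$ to $e^+$ in the graph of open edges of scale $<n$ inside $e^-+[-2L_n^3,2L_n^3]^d$. Define
$$\Theta_e=\frac{\xi_e}{q_e}\mathbf 1_e+\Big(1-\frac{\xi_e}{q_e}\Big)\rho_e .$$
At scale $0$ put $\Theta_e=\mathbf 1_e$. Each $\Theta_e$ is a unit flow from $e^-$ to $e^+$ on open edges. A unit current is bounded by $1$, so $\|\Theta_e\|_\infty\le1/q_e$.

**Lemma 6.** There is $K$ such that every deterministic flow $\theta$ satisfies
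$$\mathbb E\Big\|\sum_e\theta(e)\Theta_e\Big\|^2\le K\sum_e\theta(e)^2/c_e .$$

*Proof.* Let $e'\ne e$ with $n(e')\le n(e)$. Then $\Theta_{e'}$ does not depend on $\xi_e$ and vanishes on $e$. Averaging $\Theta_e$ over $\xi_e$ gives $\mathbf 1_e$. Hence $\mathbb E\langle\Theta_e,\Theta_{e'}\rangle=0$.

It remains to show $\mathbb E\|\Theta_e\|^2\le K/c_e$. Directly,
$$\mathbb E\|\Theta_e\|^2\le(1+\mathbb E\|\rho_e\|^2)/q_e .$$
For $d\ge3$ we have $\|\rho_e\|^2\le C$, which suffices.

For $d=2$, choose $K\ge1$ so that the claim holds at the finitely many scales not covered by Lemma 3, and induct on $n=n(e)$. Let $\theta$ be the flow of Lemma 3. Then $\sum_{e'}\theta(e')\Theta_{e'}$ is a unit flow in the graph defining $\rho_e$, because $L_n^3+2L_{n-1}^3\le2L_n^3$. Thomson's principle, orthogonality and the induction hypothesis give
$$1+\mathbb E\|\rho_e\|^2\le1+K\big(1/w_+(n)-1\big)\le K/w_+(n).\qquad∎$$

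Let $N=\lfloor\varepsilon\log r\rfloor$ with $\varepsilon>0$ small, and $\ell=L_N$. Assume $\mathbf u$ is the first coordinate vector. Choose $x$ uniformly in $Q$. Independently choose $z$ in $\{1<|z|\le\ell,\ z_1\ge|z|/2\}$ with probability proportional to $c_z|z|^2$. The normalising sum is of order $N^\gamma$.

Put $z'=(z_1,-z_2,\dots,-z_d)$. From $x$, take $\lfloor r/(2z_1)\rfloor$ pairs of steps $z,z'$, and then fewer than $2\ell$ steps $\mathbf u$, ending at $x+r\mathbf u$. The mean of this path is a deterministic flow $\theta$ between the two uniform measures. It lives within distance $\ell$ of $Q\cup Q'$, and
$$|\theta(e)|\le Cr^{1-d}N^{-\gamma}c_e|e|,\qquad\text{so}\qquad\sum_e\theta(e)^2/c_e\le Cr^{2-d}N^{-\gamma}.$$
By Lemma 6, the open flow $\Theta=\sum_e\theta(e)\Theta_e$ has mean energy at most $Cr^{2-d}N^{-\gamma}$. It lies in $Q^*$ for large $r$.

Write $\|\Theta\|^2=\sum_{x\in Q^*}W_x$ with $W_x=\sum_{e^-=x}\Theta(e)^2$. Each $W_x$ depends only on edges within distance $C\ell^3$ of $x$. Moreover $W_x\le Cr^{2-2d}\ell^{b}$ for some $b=b(d)$. Split the sum into $C\ell^{3d}$ sums of independent variables. Hoeffding's inequality gives
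$$\mathbb P\big(\|\Theta\|^2>\mathbb E\|\Theta\|^2+r^{2-d}N^{-\gamma}\big)\le C\ell^{3d}\exp(-cr^d\ell^{-b'})$$
for some $b'=b'(d)$. For small fixed $\varepsilon$ this is $O(r^{-\infty})$, which proves (4.1).

### 4.2 The stable regime

For a cube $S$ and $x\in S$, let $\rho_x^S$ be the flow of least energy from $x$ to the uniform measure on $S$, using open edges inside $S$. Currents are linear in their sources, so $\sum_{x\in S}\rho_x^S=0$. Put
$$M_p(r)=1+\max_{S,x}\big(\mathbb E\|\rho_x^S\|^{2p}\big)^{1/(2p)},$$
where $S$ ranges over cubes of dyadic side at most $r$.

Fix $\varepsilon>0$ with $2d\varepsilon<d-\alpha$. Split $Q$ and $Q'$ into $J\asymp r^{d\varepsilon}$ equal cubes each, denoted $S_i$ and $S_j'$.

The open edges between $Q$ and $Q'$ can be coupled to contain the support of a Poisson process with intensity $cr^{-s}$ per pair. This process is independent of the edges inside $Q$ and inside $Q'$. Realise its points in each $S_i\times S'_j$ as an initial segment of an infinite i.i.d. uniform sequence.

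The length of this segment has mean $cr^{d-\alpha}/J^2$, which grows like a positive power of $r$. Let $m$ be half the mean, rounded down. W.o.p. the first $m$ terms of every sequence are open edges. Summing over these $I=mJ^2\asymp r^{d-\alpha}$ terms, set
$$\Theta=\frac1I\sum_{i,j}\sum_{(x,y)}\big(-\rho_x^{S_i}+\mathbf 1_{x\to y}+\rho_y^{S_j'}\big).$$
This is a flow between the uniform measures on $Q$ and $Q'$. By disjointness of supports,
$$I^2\|\Theta\|^2=\sum_iW_i+\sum_jW_j'+\sum_{i,j}W_{ij},$$
where the terms are the energies of $I\Theta$ inside $S_i$, inside $S'_j$, and between $S_i$ and $S_j'$.

Given the edges inside $S_i$, the variable $W_i$ is the squared norm of a sum of $mJ$ independent centred vectors. The same holds for $W_j'$. The variable $W_{ij}$ is the squared norm of a sum of $m$ independent unit vectors, and the mean of that sum has squared norm $m^2/|S_i|^2\le m$. The Marcinkiewicz–Zygmund inequality in Hilbert space gives
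$$\|W_i\|_{L^p}+\|W_j'\|_{L^p}\le C_p\,mJ\,M_p(r)^2,\qquad\|W_{ij}\|_{L^p}\le C_p\,m.\tag{4.2}$$

Let $\mathcal R(r)$ be the least energy of an open flow in $Q\cup Q'$ between the two uniform measures. Using straight paths on the exceptional event and for small $r$, we obtain $\|\mathcal R(r)\|_{L^p}\le C_pr^{\alpha-d}M_p(r)^2$.

The uniform measure on a cube of side $2r$ is the average of the uniform measures on its $2^d$ children. Therefore
$$M_p(2r)\le M_p(r)+C\|\mathcal R(r)\|_{L^p}^{1/2}\le\big(1+C_pr^{(\alpha-d)/2}\big)M_p(r).$$
Since $\alpha<d$, it follows that $\sup_rM_p(r)<\infty$ for every $p$.

Each of the families $(W_i/(mJ))_i$, $(W_j'/(mJ))_j$ and $(W_{ij}/m)_{i,j}$ consists of independent variables. By (4.2) their moments of every order are bounded. So each family's average exceeds its mean by $1$ with probability $O(J^{-\infty})$. Thus $\|\Theta\|^2\le C/I\le Cr^{\alpha-d}$ w.o.p. This completes the proof of Proposition 5. ∎

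## 5. The upper bound

Call a cube $Q$ of dyadic side *good* if:

* (4.1) holds for each of its $2d$ neighbours;
* $\mu(Q)\le4\bar\mu|Q|$;
* $Q$ contains an open edge $\{y,y+2\mathbf u\}$, and hence a triangle.

By Proposition 5 and Chernoff's bound, a cube is good w.o.p. in its side.

Let $\varepsilon=(\alpha\wedge1)/(2d+4)$. For large dyadic $r$, let $r_0$ be the dyadic number in $(r^\varepsilon/2,r^\varepsilon]$. Let $U_r$ be the set of points within $\ell^\infty$-distance $r$ of a bad cube, in any position, with dyadic side in $[r_0,r]$. Then $\mathbb P(0\in U_r)=O(r^{-\infty})$.

Since $h_t\le1$, reversibility and translation invariance give, uniformly in $t$,
$$\mathbb E\|h_t\mathbf 1_{U_r}\|_\mu^2\le\mathbb E[\mu(0)P_0(Y_t\in U_r)]=\mathbb E[\mu(0)\mathbf 1_{0\in U_r}]=O(r^{-\infty}).\tag{5.1}$$
The same holds for $p_n(0,\cdot)$.

Let $\Pi_r$ be the orthogonal projection in $L^2(\mu)$ onto functions constant on the cubes of the standard grid of side $r$. Put $\mathcal E^+(f)=\sum_e\xi_e(f(e^+)+f(e^-))^2$.

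**Lemma 7.** For all $f\in L^2(\mu)$,
$$\|f-\Pi_rf\|_\mu^2\le C\phi(r)\mathcal E(f)+\|f\mathbf 1_{U_r}\|_\mu^2,\tag{5.2}$$
$$\|f\|_\mu^2\le Cr^{1/2}\mathcal E^+(f)+\|f\mathbf 1_{U_r}\|_\mu^2.\tag{5.3}$$

*Proof.* Grid cubes contained in $U_r$ are accounted for by the last term. Let $V$ be the union of the others. All their subcubes of dyadic side at least $r_0$ are good.

Let $A_\ell$ denote unweighted averaging on the grid of side $\ell$. By (4.1) and bounded overlap, $\sum_V|A_\ell f-A_{2\ell}f|^2\le C\phi(\ell)\mathcal E(f)$ for dyadic $\ell\in[r_0,r)$. Summing square roots gives
$$\sum_V|A_{r_0}f-A_rf|^2\le C\phi(r)\mathcal E(f).$$
This function is constant on good $r_0$-cubes, so inserting the weight $\mu$ costs only a constant. Also $\mu\le Cr_0^d$ on $V$, so the lattice Poincaré inequality gives
$$\sum_V\mu|f-A_{r_0}f|^2\le Cr_0^{d+2}\mathcal E(f)\le C\phi(r)\mathcal E(f).$$
On each cube $\Pi_rf$ is the best constant approximation, so (5.2) follows.

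Each point $x$ of a good $r_0$-cube $Q$ lies on a closed walk in $Q$ of odd length at most $Cr_0$: go to the triangle, around it, and back. An alternating sum along this walk gives $f(x)^2\le Cr_0\mathcal E_Q^+(f)$. Summing against $\mu$ proves (5.3), since $r_0^{d+1}\le r^{1/2}$. ∎

**Proposition 8.** W.o.p. in $t$, we have $h_u(0)\le Ca(u)^{-d}$ for all $u\ge t$.

*Proof.* We have $\|\Pi_rh_u\|_\mu^2\le r^{-d}$ and $\partial_u\|h_u\|_\mu^2=-2\mathcal E(h_u)$. Averaging (5.2) over $u\in[t,2t]$ gives
$$\|h_{2t}\|_\mu^2\le\frac{C\phi(r)}t\|h_t\|_\mu^2+r^{-d}+\frac1t\int_t^{2t}\|h_u\mathbf 1_{U_r}\|_\mu^2\,du .$$
Take $r$ comparable to a small constant times $a(t)$, so that $C\phi(r)/t\le\frac12(a(t)/a(2t))^d$. By (5.1), the numbers $z_j=a(2^j)^d\|h_{2^j}\|_\mu^2$ satisfy $z_{j+1}\le z_j/2+C$ w.o.p. in $2^j$.

Deterministically $z_i\le2^{bi}$ for some constant $b$. Iterating from $i=\lfloor j/(b+1)\rfloor$ gives $z_j\le1+2C$ w.o.p. in $2^j$. A union bound and monotonicity finish the proof. ∎

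By (2.3) and Borel–Cantelli, this proves both upper bounds of Theorem 1. In all regimes it also shows that $a(n)^dp_n(0,0)$ is bounded in every $L^p$.

## 6. The planar lower bound

In this section $d=\alpha=2$. We repeatedly use
$$\sum_{n(e)\ge n}q_e|\nabla_ef|^2\le CL_n^{-2}\|f\|_2^2.\tag{6.1}$$

### 6.1 Corrected test functions

For $n\ge3$ put $r_n=L_n/n^2$. Let $\eta_{x,n}$ be the unique minimiser of
$$\mathcal E_{<n}(\eta)+8(1-\eta(x))^2$$
among functions vanishing outside the ball $B(x,r_n)$. Then $0\le\eta_{x,n}\le1$, and the minimum is at most $8$. Let $\operatorname{Cap}_n$ be the expected minimum.

For $e$ of scale $n$ put $\zeta_e=\frac12(\eta_{e^+,n}-\eta_{e^-,n})$. It depends only on edges of scale $<n$. The two balls are disjoint, and the expected number of open edges between them is $O(n^{-8})$. Hence
$$\mathbb E\big[\mathcal E_{<n}(\zeta_e)+4(1-\nabla_e\zeta_e)^2\big]\le\tfrac12\operatorname{Cap}_n+Cn^{-8}.\tag{6.2}$$

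Given $n_0\ge3$, an integer $N$, and a deterministic finitely supported $f$, define
$$g_N[f]=-\sum_{n_0\le n(e)\le N}(\xi_e-q_e)(\nabla_ef)\,\zeta_e .$$
Call the edges in this sum *corrected*. Distinct summands are orthogonal, because the factor $\xi_e-q_e$ of an edge of largest scale is independent of all other factors.

**Lemma 9.** There is $C_1$, independent of $n_0,N,f$, such that
$$\mathbb E\,\mathcal E(f+g_N[f])\le\sum_eq_eb_e|\nabla_ef|^2 .$$
Here $b_e=\frac12\operatorname{Cap}_{n(e)}+C_1n(e)^{-4}$ for corrected edges, and $b_e=1$ otherwise.

*Proof.* Fix $e'$ and expand $\mathbb E[\xi_{e'}|\nabla_{e'}(f+g_N[f])|^2]$.

A summand with $n(e)>n(e')$ remains orthogonal to all other terms under the weight $\xi_{e'}$. After summation over $e'$, these summands contribute at most
$$\sum_{e\text{ corrected}}q_e|\nabla_ef|^2\,\mathbb E\,\mathcal E_{<n(e)}(\zeta_e).$$

Let $T_{e'}$ be the increment on $e'$ of the sum of the summands with $e\ne e'$ and $n(e)\le n(e')$. It is centred and independent of $\xi_{e'}$. If $e'$ is not corrected, the remaining contribution is $q_{e'}(|\nabla_{e'}f|^2+\mathbb ET_{e'}^2)$.

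If $e'$ is corrected, then on $\{\xi_{e'}=1\}$ the remaining increment is $(\nabla_{e'}f)\big(1-(1-q_{e'})\nabla_{e'}\zeta_{e'}\big)+T_{e'}$. It contributes at most
$$4q_{e'}|\nabla_{e'}f|^2\big(\mathbb E(1-\nabla_{e'}\zeta_{e'})^2+q_{e'}^2\big)+2q_{e'}\mathbb ET_{e'}^2 .$$

Finally, orthogonality, (6.1) and $\|\zeta_e\|_2^2\le Cr_{n(e)}^2$ give
$$\sum_{e'}q_{e'}\mathbb ET_{e'}^2\le C\sum_{e\text{ corrected}}q_e|\nabla_ef|^2n(e)^{-4}.$$
Adding these bounds and using (6.2) proves the lemma. ∎

**Lemma 10.** One can choose $n_0$ and $K$ so that, for all $N$ and $f$,
$$\mathbb E\,\mathcal E(f+g_N[f])\le K\mathcal D_-(f)+\sum_{n(e)>N}q_e|\nabla_ef|^2.\tag{6.3}$$

*Proof.* Put $K=\max_{0\le m<n_0}1/w_-(m)\ge1$. By Lemma 9 it suffices to prove
$$\tfrac12\operatorname{Cap}_n+C_1n^{-4}\le Kw_-(n)\qquad(n\ge n_0).$$
We induct on $n$. Constants below do not depend on $n_0$ or $K$.

Let $N=n-\lceil2\log n\rceil-1$ and $g=g_N[f_N]$. The induction hypothesis gives (6.3) for this $N$. The function $f_N+g$ vanishes outside $B(0,r_n)$. Using it as a competitor,
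$$\operatorname{Cap}_n\le K\mathcal D_-(f_N)+CL_N^{-2}\|f_N\|_2^2+8\,\mathbb Eg(0)^2 .$$
By (3.3), $\|f_N\|_2^2\le CL_N^2Z(N)^{-2}$.

An edge of scale $m$ contributes to $g(0)$ only if it has an endpoint in $B(0,r_m)$. Such edges have total $q$-weight at most $Cm^{-4}$, and on them $|\nabla_ef_N|\le(m+1)/Z(N)$. By orthogonality, $\mathbb Eg(0)^2\le CZ(N)^{-2}$.

Since $Z(N)/Z(n)=1+O(\log n/n)$, Lemma 4 yields
$$\tfrac12\operatorname{Cap}_n+C_1n^{-4}\le\frac{K\pi}{Z_-(n)}(1+Cn^{-2\delta}).$$
By (3.2) this is at most $Kw_-(n)$, provided $n_0$ was chosen large. ∎

### 6.2 An almost sure cutoff function

Fix a large constant $A$. Let $t=2^j$ and $r=Aa(t)$. Choose integers $M,N$ and a dyadic $t_0$ with
$$M\asymp rj^{-5},\qquad\ell:=L_N\asymp rj^{-16},\qquad t_0\asymp tj^{-3}.$$
Put
$$\chi(x)=(1-|x|/r)_+,\quad g=g_N[\chi],\quad F=\chi+g,\quad\Gamma(x)=\sum_{e\ni x,\ n(e)\le N}\xi_e|\nabla_eF|^2 .$$
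Write $\Gamma(Q)=\sum_{x\in Q}\Gamma(x)$. For the rest of this section $j\ge j_0(A)$, and constants $C$ do not depend on $A$.

**Lemma 11.** With probability $1-O(j^{-2})$:

1. $\|g\|_\infty\le1/j$;
2. $\Gamma(Q)\le Cj^\gamma M^2/r^2$ for every square $Q$ of the grid of side $M$;
3. $\mathcal E_{>N}(F)\le C\log j$;
4. $E_0\chi(Y_{t_0})\ge3/4$.

*Proof.* For $0\le n\le N$ and each square of the grid of mesh $L_n$ meeting $B(0,3r)$, count the open edges of scale at least $n$ touching it. Let $V\ge1$ be the largest count. There are $O(r^2)$ counts, each a sum of independent Bernoulli variables with bounded mean. Hence $\mathbb EV^6\le Cj^6$.

Group the terms of $g$ as $\sum_{n,J}g_{n,J}$, according to the scale $n$ and the $L_n$-square $J$ containing $e^-$. Within a group,
$$\sum_e|\xi_e-q_e|\le CV,\qquad|\nabla_e\chi|\le L_n/r,\qquad\mathcal E(\zeta_e)\le CV.$$
Therefore
$$\|g_{n,J}\|_\infty\le CVL_n/r,\qquad\mathcal E(g_{n,J})\le CV^3L_n^2/r^2 .$$
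For fixed $n$ the supports have bounded overlap. So $\|g\|_\infty\le CV\ell/r$, which gives (1).

Let $S$ have diameter $O(\ell)$. Only $C(\ell/L_n)^2$ groups of scale $n$ affect $\Gamma(S)$. The energy of $\chi$ on the edges counted by $\Gamma(S)$ is at most $CNV\ell^2/r^2$. The triangle inequality over scales gives $\Gamma(S)\le CN^2V^3\ell^2/r^2$, so
$$\mathbb E\Gamma(S)^2\le Cj^{10}(\ell/r)^4.$$
The field $\Gamma$ has range of dependence $O(\ell)$. For a square $Q$ of side $M$ it follows that
$$\operatorname{Var}\Gamma(Q)\le C(M/\ell)^2j^{10}(\ell/r)^4\le Cj^{-12}(M/r)^4 .$$

To bound the mean, take a $C/r$-Lipschitz $f$ supported in the square of side $5M$ concentric with $Q$, such that $f-\chi$ is constant on the concentric square of side $3M$. Then $\Gamma(Q)\le2\mathcal E(f+g_N[f])$ and $|\nabla_ef|\le C(|e|\wedge M)/r$. By (6.3) and (3.1),
$$\mathbb E\Gamma(Q)\le C(j^\gamma+\log j)M^2/r^2.$$
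Only $O(j^{10})$ squares have $\Gamma(Q)\ne0$, so Chebyshev's inequality gives (2).

The variable $\mathcal E_{>N}(\chi)$ is a sum of independent $[0,1]$-valued variables with total mean $O(\log j)$. It is therefore at most $C\log j$ with probability $1-O(j^{-2})$. The function $g$ is independent of the edges of scale $>N$, and $\sum_{n(e)=n}q_e|\nabla_e\chi|^2\le C$. So (6.1) and orthogonality give
$$\mathbb E\,\mathcal E_{>N}(g)\le C\ell^{-2}\,\mathbb E\|g\|_2^2\le C\ell^{-2}\sum_{n_0\le n\le N}r_n^2\le CN^{-4}.$$
This proves (3).

Finally, the spectral theorem gives
$$\sum_x\mu(x)E_x(\chi(Y_{t_0})-\chi(x))^2\le2t_0\mathcal E(\chi).$$
Take expectations and translate $x$ to the origin. We have $\mathbb E\,\mathcal E(\chi)\le Cj$ and
$$\|\chi(\cdot+z)-\chi\|_2^2\ge c(|z|\wedge r)^2=cr^2(1-\chi(z))^2 .$$
Thus $\mathbb EE_0(1-\chi(Y_{t_0}))^2\le Ct_0j/r^2\le Cj^{-2}$, which gives (4). ∎

### 6.3 Completion of the proof of Theorem 1

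Almost surely, for all large $j$, the conclusions of Lemma 11 hold, and the bound of Proposition 8 holds for $u\ge t_0$. For $u\in[t_0,t]$ we have $a(u)^2\asymp uj^\gamma$ and, by (2.2), $\mathcal E(h_u)\le Cu^{-2}j^{-\gamma}$. We integrate
$$\partial_uE_0F(Y_u)=-\mathcal E_{>N}(h_u,F)-\mathcal E_{\le N}(h_u,F).$$

*Long edges.* By Cauchy–Schwarz and Lemma 11(3),
$$\int_{t_0}^t|\mathcal E_{>N}(h_u,F)|\,du\le Cj^{-\gamma/2}(\log j)^{3/2}=o(1).$$

*Short edges.* The planar resistance bound gives $\max_Qh_u\le(h_u)_Q+C(j\,\mathcal E_Q(h_u))^{1/2}$. Sum over the $O(r^2/M^2)$ relevant squares, using Lemma 11(2):
$$\sum_xh_u\Gamma\le Cj^\gamma r^{-2}\Big(1+Mr\big(j\,\mathcal E(h_u)\big)^{1/2}\Big)\le Cj^\gamma r^{-2}.$$
Here we used $Mrj^{1/2}/t_0\to0$. Also $\sum_x\Gamma\le Cj^\gamma$. Hölder's inequality gives $\sum_xh_u^{2/3}\Gamma\le Cj^\gamma r^{-4/3}$.

For $b,b'\ge0$ we have $(b-b')^2\le3(b-b')(b^{1/3}-b'^{1/3})(b\vee b')^{2/3}$. By Cauchy–Schwarz,
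$$\mathcal E_{\le N}(h_u,F)^2\le Cj^\gamma r^{-4/3}\,\mathcal E(h_u,h_u^{1/3}).$$
The heat equation and Jensen's inequality give
$$\partial_u\sum_x\mu h_u^{4/3}=-\tfrac43\mathcal E(h_u,h_u^{1/3}),\qquad\sum_x\mu h_u^{4/3}\le\|h_u\|_\mu^{2/3}\le Ca(u)^{-2/3}.$$
Hence, for dyadic $u\in[t_0,t)$,
$$\int_u^{2u}|\mathcal E_{\le N}(h_v,F)|\,dv\le C\big(uj^\gamma r^{-4/3}a(u)^{-2/3}\big)^{1/2}\le C(a(u)/r)^{2/3}.$$
The sum over these $u$ is at most $CA^{-2/3}$.

By Lemma 11(1) and (4), for $A$ large,
$$P_0(|Y_t|\le r)\ge E_0\chi(Y_t)\ge\tfrac34-CA^{-2/3}-o(1)\ge\tfrac12 .$$
Cauchy–Schwarz gives $\frac14\le\mu(B(0,r))\,h_{2t}(0)$. By the ergodic theorem, eventually $\mu(B(0,r))\le Cr^2$. Thus $h_{2t}(0)\ge c\,a(t)^{-2}$ for all large dyadic $t$.

Monotonicity and (2.3) give the almost sure lower bound. Fatou's lemma gives the annealed one for large $n$, and positivity covers the remaining $n$. ∎

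## 7. Exact asymptotics: proof of Theorem 2

Now $(d,s)\notin\{(1,2),(2,4)\}$. Fix $\lambda_0>0$ and $k_0\in\mathbb R^d$. For large $t$ put $\lambda=\lambda_0/t$, $k=k_0/a(t)$, $\omega(x)=\mathrm e^{ik\cdot x}$ and
$$\Phi(x)=\int_0^\infty\lambda\mathrm e^{-\lambda u}E_x\omega(Y_u)\,du .$$

**Proposition 12.** Along $t=t_j=\exp\sqrt j$, almost surely $\Phi(0)\to\lambda_0/(\lambda_0+\Psi(k_0))$.

In the diffusive regime with $d\le2$, this follows from (D1). In the remaining cases $a(t)^d\ge t^{1+\varepsilon_0}$ for large $t$, for some $\varepsilon_0\in(0,\frac12]$. We assume this in §§7.1–7.2.

### 7.1 Variance bounds

Let $Hf(x)=\sum_y\xi_{xy}(f(x)-f(y))$. Then $|\Phi|\le1$, and $\Phi$ is the unique bounded solution of $H\Phi=\lambda\mu(\omega-\Phi)$. The operator $(\lambda\mu+H)^{-1}$ has kernel
$$G(x,y)=\int_0^\infty\mathrm e^{-\lambda u}h_u(x,y)\,du.$$

Write $\nabla_zf=f(z)-f(0)$. The field $\Phi/\omega$ is stationary, so summation by parts gives, for $f\in\{\Phi,\omega\}$,
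$$\tfrac12\sum_z\mathbb E\big[\xi_{0z}\nabla_z\Phi\,\overline{\nabla_zf}\big]=\lambda\,\mathbb E\big[\mu(0)(1-\Phi(0))\overline{f(0)}\big].\tag{7.1}$$
In particular,
$$\sum_z\mathbb E\big[\xi_{0z}|\nabla_z\Phi|^2\big]\le C\lambda.\tag{7.2}$$

Let superscripts $0$ and $1$ mean that a given edge $\{x,y\}$, of length greater than $1$, is forced closed or open. Subtracting the two equations for $\Phi$ gives
$$\Phi^1-\Phi^0=-\big(G^0(\cdot,y)-G^0(\cdot,x)\big)\big(\Phi^1(y)-\Phi^1(x)\big)+\lambda\sum_{v\in\{x,y\}}G^0(\cdot,v)(\omega-\Phi^1)(v).\tag{7.3}$$

Let $\nu$ be $\delta_0$ or $\delta_z-\delta_0$, and put
$$S_\nu=\sum_x\Big|\sum_v\nu(v)G(0,x+v)\Big|^2\le4\lambda^{-2}.$$
Apply the Efron–Stein inequality and (7.3), and translate an endpoint of the resampled edge to the origin. This gives
$$\operatorname{Var}\nu(\Phi)\le2\sum_yq_y(1-q_y)\,\mathbb E\big[S_\nu^0\,(|\nabla_y\Phi^1|+2\lambda)^2\big],$$
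with superscripts referring to $\{0,y\}$. For any $B$ we have $(1-q_y)\mathbb P(S_\nu^0>B)\le\mathbb P(S_\nu>B)$. By (7.2),
$$\operatorname{Var}\nu(\Phi)\le CB\lambda+C\lambda^{-2}\,\mathbb P(S_\nu>B).\tag{7.4}$$

Apply Proposition 8 for $u\ge t^{1/4}$, and use $h_u\le1$ for smaller $u$. W.o.p.,
$$S_{\delta_0}\le\int_0^\infty u\,\mathrm e^{-\lambda u}h_u(0)\,du\le Ct^{1-\varepsilon_0}.$$
Hence
$$\operatorname{Var}\Phi(0)\le Ct^{-\varepsilon_0}.\tag{7.5}$$

In the critical regime, where now $d\ge3$, we need a second bound. Fix $\varepsilon>0$ and let $|z|\ge t^\varepsilon$. Lattice paths give $\|h_u(\cdot+z)-h_u\|_2\le C|z|\mathcal E(h_u)^{1/2}$. By (2.2) and Proposition 8 for $u\ge t^{\varepsilon/2}$, w.o.p.
$$S_{\delta_z-\delta_0}^{1/2}\le2t^{\varepsilon/2}+C\int_1^\infty u^{-3/4}\min(1,|z|u^{-1/2})\,du\le C|z|^{1/2}.$$
So for large $t$, (7.4) yields
$$\operatorname{Var}\nabla_z\Phi\le C|z|/t\qquad(|z|\ge t^\varepsilon).\tag{7.6}$$

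### 7.2 The mean

By (7.5) and Borel–Cantelli, it remains to find the limit of $m=\mathbb E\Phi(0)$. Note that $\mathbb E[\mu(0)\Phi(0)]=\bar\mu m+o(1)$. In the diffusive regime, (D2) therefore finishes the proof.

In the other two regimes, comparison with integrals gives
$$\frac t2\sum_zq_z|\nabla_z\omega|^2=t\sum_zq_z(1-\cos k\cdot z)\longrightarrow\bar\mu\Psi(k_0)/\vartheta.\tag{7.7}$$
Put $\ell=a(t)/\log t$ in the stable regime and $\ell=t^\varepsilon$ in the critical regime. The terms with $|z|\le\ell$ contribute at most $C\varepsilon+o(1)$ to (7.7). By (7.5) and (7.6) respectively,
$$t\sum_{|z|>\ell}q_z\operatorname{Var}\nabla_z\Phi\longrightarrow0.\tag{7.8}$$

Equation (7.1) with $f=\omega$ reads
$$\lambda_0\bar\mu(1-m)+o(1)=\frac t2\sum_zq_z\,\mathbb E[\nabla_z\Phi^1]\,\overline{\nabla_z\omega},\tag{7.9}$$
with superscripts referring to $\{0,z\}$. By (7.2) and Cauchy–Schwarz, the terms with $|z|\le\ell$ contribute $O(\sqrt\varepsilon)+o(1)$.

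For $|z|>\ell$ put $R_z=G(0,0)+G(z,z)-2G(0,z)$. Since $G(0,z)\le G(0,0)\wedge G(z,z)$, equation (7.3) gives
$$\nabla_z\Phi^1=\frac{\nabla_z\Phi^0}{1+R_z^0}+O(\lambda).$$
We have $\mathbb E\nabla_z\Phi=m\nabla_z\omega$, and the edge is closed with probability at least $\frac12$. Therefore
$$\mathbb E\nabla_z\Phi^1=m\,(\nabla_z\omega)\,\mathbb E\frac1{1+R_z^0}+O\big(\lambda+(\operatorname{Var}\nabla_z\Phi)^{1/2}\big).$$
By (7.7) and (7.8), the error terms contribute $o(1)$ to (7.9).

We claim that $\mathbb E(1+R_z^0)^{-1}\to\vartheta$ as $\lambda\to0$ and $|z|\to\infty$. The resistance from $x$ to infinity is $R(x)=\int_0^\infty h_u(x,x)\,du$. It has finite mean by Proposition 8. So $\vartheta>0$, and $G(x,x)\to R(x)$ in $L^1$, uniformly in $x$.

Next, $\mathbb Eh_u(0,z)\le\mathbb Eh_u(0,0)$ and $\sum_z\mathbb Eh_u(0,z)\le1$. Dominated convergence gives $\mathbb EG(0,z)\to0$, uniformly in $\lambda$. By mixing of the product measure, $R(0)$ and $R(z)$ are asymptotically independent. Forcing the edge closed changes the law by $q_z$ in total variation. This proves the claim.

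Thus (7.9) becomes
$$\lambda_0(1-m)=m\Psi(k_0)+O(\sqrt\varepsilon)+o(1).$$
Letting $t\to\infty$ and then $\varepsilon\to0$ proves Proposition 12. ∎

### 7.3 The continuous-time return probability

Let $\varphi_u$ be the probability density with Fourier transform $\mathrm e^{-u\Psi}$. By Fubini, almost surely the convergence in Proposition 12 holds for all rational $\lambda_0>0$ and almost every $k_0$. The corresponding functions $\mathrm e^{-\lambda_0u}$ span a dense subspace of $L^1(0,\infty)$.

For rational $\varepsilon\in(0,1)$ and $t=t_j$, put
$$\bar h=\frac1\varepsilon\int_1^{1+\varepsilon}h_{ut}\,du,\qquad\bar\varphi=\frac1\varepsilon\int_1^{1+\varepsilon}\varphi_u\,du .$$
Rescale the probability measure $\bar h\mu$ by $a(t)$. By the density just noted, its characteristic function converges almost everywhere to that of $\bar\varphi$. So it converges weakly to $\bar\varphi(x)\,dx$.

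Let $r$ be the dyadic number in $(\varepsilon a(t)/2,\varepsilon a(t)]$. By (2.2), (5.1), (5.2) and Proposition 8, almost surely for large $j$,
$$\|h_t-\Pi_r\bar h\|_\mu\le\|h_t-\Pi_rh_t\|_\mu+\|h_t-\bar h\|_\mu\le C\varepsilon^{(\alpha\wedge1)/2}a(t)^{-d/2}.\tag{7.10}$$
Moreover,
$$\|\Pi_r\bar h\|_\mu^2=\sum_Q\frac{(\bar h\mu)(Q)^2}{\mu(Q)},$$
where $Q$ runs over the grid cubes $r(i+[0,1)^d)$. For each fixed $i$, the law of large numbers gives $\mu(Q)/r^d\to\bar\mu$. Large $i$ are controlled by tightness and $\mu(Q)\ge r^d$.

Consequently, along any subsequence on which $r/a(t)\to b$,
$$a(t)^d\|\Pi_r\bar h\|_\mu^2\longrightarrow\bar\mu^{-1}\|A_b\bar\varphi\|_{L^2(\mathbb R^d)}^2,$$
where $A_b$ averages over the grid of mesh $b\le\varepsilon$. As $\varepsilon\to0$, we have $A_b\bar\varphi\to\varphi_1$ in $L^2$. With (7.10), this gives
$$a(t_j)^dh_{2t_j}(0)\longrightarrow\bar\mu^{-1}\|\varphi_1\|_{L^2}^2=\bar\mu^{-1}\varphi_2(0).$$
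By homogeneity of $\Psi$, we have $\varphi_2(0)=\varphi_1(0)\lim_t(a(t)/a(2t))^d$. Since $h_t(0)$ is monotone and $t_{j+1}/t_j\to1$,
$$a(t)^dh_t(0)\longrightarrow\varphi_1(0)/\bar\mu=\kappa\quad\text{almost surely.}\tag{7.11}$$

### 7.4 Discrete time

Write $p_n(0,0)=\int_{-1}^1x^n\,\nu(dx)$ by the spectral theorem, and put $f=p_n(0,\cdot)-p_{n+1}(0,\cdot)$. Then
$$\mathcal E^+(f)=\int x^{2n}(1-x)^2(1+x)\,\nu(dx)\le\frac Cn\,p_{2\lfloor n/2\rfloor}(0,0).$$
Apply (5.3) with $r\asymp n$, together with (5.1) and Proposition 8. Almost surely, $\|f\|_\mu^2\le Cn^{-1/2}a(n)^{-d}$ for large $n$. Hence
$$p_{2n}(0,0)-p_{2n+1}(0,0)=\langle p_n(0,\cdot),f\rangle_\mu=o(a(n)^{-d}).$$
Monotonicity of $p_{2n}(0,0)$ and Poisson concentration now give, for each $\varepsilon\in(0,1)$,
$$h_{(2+\varepsilon)n}(0)-o(a(n)^{-d})\le p_{2n}(0,0)\le h_{(2-\varepsilon)n}(0)+o(a(n)^{-d}).$$
By (7.11), $a(n)^dp_n(0,0)\to\kappa$ almost surely along even times, and therefore also along odd times. The moment bounds from Section 5 give convergence in every $L^p$. ∎
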